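\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{th_old}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
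\newtheorem{defi}[thm]{Definition}

\begin{document}

\title{MULTIPLE POINTS OF CURVES IN A TORUS AND THE LATTICE WIDTH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be an $n$-dimensional convex body of lattice width $\omega$. We ask
how small the $\Delta$-degree of a curve in the $n$-dimensional torus can be, given
that the curve has a point of multiplicity $m$. Equivalently, we estimate the
Seshadri constant of a toric variety at a general point. The best known lower bound
for this degree was $m\omega/n$.

Over $\CC$ we prove the bound $m\omega/(19\sqrt n)$ for every $\Delta$, and the bound
$m\omega/(3\log 24n)$ for centrally symmetric $\Delta$. On the other hand, in every
positive characteristic we find curves of degree $O(m\omega\log n/n)$. Hence the true
order of magnitude depends on the characteristic. We also deduce a flatness
theorem for convex bodies whose lattice points lie on a hypersurface.
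\end{abstract}

\maketitle

\section{Introduction}

Fix a lattice $M$ of rank $n$, a convex body $\Delta\subset M_\RR$, and an
algebraically closed field $\KK$. Let $T=\Hom(M,\KK^*)$ be the corresponding torus
and let $e$ be its unit. A curve $C\subset T$ has a \emph{$\Delta$-degree}
$\deg_\Delta C$, which can be read off from its tropicalization
(Def.~\ref{def_degree}). For a lattice polytope $\Delta$, this is the number of zeros
on $C$ of a general Laurent polynomial with Newton polytope $\Delta$.

How singular can a curve of a given degree be? Since $T$ is homogeneous, the answer
is encoded in the number
\begin{equation}\label{eq_seshadri}
\eps_\KK(\Delta)=\inf_{C\ni e}\frac{\deg_\Delta C}{\mult_eC},
\end{equation}
where $C$ runs over irreducible curves. For a lattice polytope this is the
\emph{Seshadri constant} of the associated polarized toric variety at a general point.
One-parameter subgroups show that it is at most the lattice width $\omega(\Delta)$.

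The planar case is the subject of Kalinin's paper \cite{kalinin}. He shows that an
$m$-fold point of a curve whose Newton polygon has lattice width at least $m$ occupies an area of at
least $\frac38m^2$ in this polygon, and he points out that the related inequality
between volume and width is harder for $n>2$. Ito \cite{ito2} proved the sharp
inequality $\eps_\CC(\Delta)\geq\frac34\omega(\Delta)$ for $n=2$. For an irreducible
curve with Newton polygon $\Delta$ it reads $\area(\Delta)\geq\frac38m\,\omega(\Delta)$.
In arbitrary dimension, Ambro and Ito \cite{ambroito} proved that
\begin{equation}\label{eq_AI}
\frac{\omega(\Delta)}{n}\leq\eps_\CC(\Delta)\leq\omega(\Delta).
\end{equation}

This paper is about the factor $n$ in \eqref{eq_AI}. We show that over $\CC$ it is far from the truth:
\begin{equation}\label{eq_main}
\eps_\CC(\Delta)\geq\frac{\omega(\Delta)}{19\sqrt n}\ \text{ for all }\Delta,
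\qquad
\eps_\CC(\Delta)\geq\frac{\omega(\Delta)}{3\log (24n)}\ \text{ for centrally symmetric }\Delta.
\end{equation}
The same estimates hold for any finite set of well separated points of the compact
torus in place of $e$; see Theorems \ref{th_general} and \ref{th_symmetric} in Section \ref{formulation}.

In characteristic $p$, on the contrary, the factor $n$ is correct up to a logarithm.
There are simplices with
\begin{equation}\label{eq_charp}
\eps_\KK(\Delta)\leq\frac{64\log(25pn^2)}{n}\,\omega(\Delta);
\end{equation}
see Theorem \ref{th_charp} and Proposition \ref{prop_frobenius}. So the Seshadri
constant of one and the same toric variety can drop by a factor of order
$\sqrt n/\log n$ under reduction modulo a fixed prime. In particular, no argument which is valid in all
characteristics can prove the first inequality in \eqref{eq_main}.

\begin{rem}
These results concern large $n$. The bounds \eqref{eq_main} are better than
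\eqref{eq_AI} for $n>361$ and $n\geq19$, respectively; the constants are not optimized.
We have not decided whether the dependence on $n$ can be removed altogether over $\CC$;
see Section \ref{discussion}.
\end{rem}

Earlier estimates of $\eps_\CC(\Delta)$ use lattice projections and degenerations
\cite{ito1}, and exact values are known for special families of polytopes \cite{ito3}. Nagata's conjecture,
which motivated \cite{kalinin}, has recently been proved \cite{openai}. That result is about very general points,
while the point $e\in T$ has no moduli. The flatness theorem, which is closely related to \eqref{eq_AI},
is now known with a linear constant \cite{wangxue}. In view of \eqref{eq_charp}, a bound on covering radii
does not formally yield \eqref{eq_main} through Proposition \ref{prop_frobenius}, or through any other characteristic-free reduction.

Our proof of \eqref{eq_main} is analytic. We glue a logarithmic pole into a
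torus-invariant plurisubharmonic function. Estimating Seshadri constants by such poles goes back to
Demailly \cite{demailly}; the closest result is Lazarsfeld's bound for abelian varieties
in terms of the shortest period \cite{lazarsfeld}, where the norm is Euclidean.
To handle an arbitrary norm we take the maximum of a function of one complex variable over
linear functionals. This device appears in Lundin's formula \cite{lundin}, and a conformal map of a strip is used in a similar
way by Nazarov \cite{nazarov}. The additional observation is that the resulting
function is \emph{almost} torus-invariant away from its pole, so only a small error has to be
absorbed by a Euclidean structure. The proof of \eqref{eq_charp} uses Weil's bound much as in the construction of
small-bias sets in \cite{aghp}.

\section{Preliminaries}\label{preliminaries}

\subsection{The tropical degree of a curve}
Let $N$ be the lattice dual to $M$, and write $\chi^\alpha$ for the character
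of $T$ given by $\alpha\in M$. A \emph{convex body} is a compact convex set with
non-empty interior. For any non-empty compact convex $\Delta\subset M_\RR$ we put
$h_\Delta(v)=\max_{\xi\in\Delta}\la\xi,v\ra$, where $v\in N_\RR$.

Let $C\subset T$ be a closed irreducible curve. Let $\iota:C^\circ\to C$ be its
normalization and $\overline C$ the smooth projective model of $C^\circ$.
The points of $S=\overline C\setminus C^\circ$ are called \emph{punctures}. Each
puncture $s$ defines a vector $u_s\in N$ by the rule
$\la\alpha,u_s\ra=-\ord_s(\chi^\alpha\circ\iota)$. These vectors span the rays of the tropical
curve of $C$ for the trivial valuation, and they are balanced: $\sum_su_s=0$.

\begin{defi}\label{def_degree}
The \emph{$\Delta$-degree} of $C$ is $\deg_\Delta C=\sum_{s\in S}h_\Delta(u_s)$.
\end{defi}

The degree is monotone in $\Delta$, homogeneous, and additive under Minkowski sums.
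By the balancing condition, it does not change when $\Delta$ is translated. If $\Delta$ is a rational polytope, then
$\deg_\Delta C$ is the intersection number of the closure of $C$ with the toric $\QQ$-divisor of
$\Delta$. A Laurent polynomial supported in $\Delta$ has a pole of order at most
$h_\Delta(u_s)$ at $s$. Therefore it either vanishes on $C$ or has at most $\deg_\Delta C$ zeros on $C^\circ$.

For $a\in C^\circ$, let $m_a$ be the least order at $a$ of the pull-backs of local coordinates centered at $\iota(a)$.
Then $\mult_pC=\sum_{\iota(a)=p}m_a$.

\subsection{Lattice width and separated sets}

\begin{defi}
For $v\in N_\RR$ put $\omega_v(\Delta)=h_\Delta(v)+h_\Delta(-v)$. The
\emph{lattice width} of $\Delta$ is $\omega(\Delta)=\min_{v\in N\setminus\{0\}}\omega_v(\Delta)$.
\end{defi}

\begin{ex}\label{ex_subgroup}
A primitive vector $v\in N$ defines a one-parameter subgroup. It is a smooth curve
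with two punctures, whose vectors are $\pm v$, so its degree is $\omega_v(\Delta)$. Hence
$\eps_\KK(\Delta)\leq\omega(\Delta)$ over any $\KK$.
\end{ex}

Now let $\KK=\CC$. We write points of $N_\CC$ as $z=x+iy$ with $x,y\in N_\RR$. The map
$\exp:N_\CC\to T$, defined by $\chi^\alpha(\exp z)=e^{\la\alpha,z\ra}$, has kernel $2\pi iN$. We put
$\Log(\exp z)=x$. The subgroup $\exp(iN_\RR)$ is the \emph{compact torus}.

\begin{defi}\label{def_separation}
Let $Z$ be a non-empty finite subset of the compact torus. Its \emph{separation} is
$$\omega(\Delta,Z)=\min\{\omega_v(\Delta)\ |\ v\in N_\RR\setminus\{0\},\ \exp(2\pi iv)=p'p^{-1}\text{ for some }p,p'\in Z\}.$$
\end{defi}

Note that $\omega(\Delta,\{e\})=\omega(\Delta)$.

\subsection{A norm and its Euclidean majorant}
For a convex body $\Delta$ containing $0$, we define a norm on $N_\CC$ by
$$\|z\|=\max_{\xi\in\Delta}|\la\xi,z\ra|.$$
Clearly, $\omega_v(\Delta)\leq2\|v\|$ for $v\in N_\RR$.

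\begin{lemma}\label{lemma_john}
There are points $\xi_1,\dots,\xi_k\in\Delta$ and numbers $c_j>0$ with $\sum c_j=n$ such that
$$\|z\|^2\leq Q(z):=\sum_jc_j|\la\xi_j,z\ra|^2\quad\text{for all }z\in N_\CC.$$
\end{lemma}

\begin{proof}
Choose the Euclidean structure whose unit ball is the ellipsoid of minimal volume containing
$\conv(\Delta\cup-\Delta)$. By John's theorem \cite{john}, there are unit vectors
$\xi_j\in\conv(\Delta\cup-\Delta)$ and numbers $c_j>0$ with $\sum c_j\,\xi_j\otimes\xi_j=\mathrm{Id}$.
Unit vectors are extreme points of the ball, so $\xi_j\in\Delta\cup-\Delta$, and after changing signs
$\xi_j\in\Delta$. Taking traces gives $\sum c_j=n$. Finally, for $\xi\in\Delta$ we have
$|\la\xi,z\ra|^2=\la\xi,x\ra^2+\la\xi,y\ra^2\leq|x|^2+|y|^2=Q(z)$.
\end{proof}

\subsection{A lemma about logarithmic poles}
We abbreviate ``plurisubharmonic'' to ``psh''. A function $V$ on $T$ has a
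\emph{pole of order at least $\nu$} at $p$ if $V(p\exp z)\leq\nu\log\|z\|+O(1)$ as $z\to0$.
The next lemma is standard.

\begin{lemma}\label{lemma_poles}
Let $V$ be a psh function on $T$ which is finite outside a finite set $Z$ and has a pole of
order at least $\nu$ at each point of $Z$. Suppose that $V\leq h_{\Delta'}\circ\Log+\mathrm{const}$ for a convex body $\Delta'$. Then every irreducible curve $C$ satisfies
$$\nu\sum_{p\in Z}\mult_pC\leq\deg_{\Delta'}C.$$
\end{lemma}

\begin{proof}
The function $V\circ\iota$ is subharmonic on $C^\circ$ and is not identically $-\infty$. Let $t$ denote a local parameter on $\overline C$.
Near $a\in\iota^{-1}(Z)$ we have $V\circ\iota\leq\nu m_a\log|t|+O(1)$. Near a puncture $s$ we have
$\Log\circ\,\iota=-u_s\log|t|+O(1)$, and hence $V\circ\iota\leq-h_{\Delta'}(u_s)\log|t|+O(1)$.

Suppose that $b=\nu\sum_{p\in Z}\mult_pC-\deg_{\Delta'}C$ is positive, and choose
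$a_0\in C^\circ\setminus\iota^{-1}(Z)$. There is a function $G$ on $\overline C$ which is harmonic except for the singularities
$\nu m_a\log|t|$ at the points $a$, $-h_{\Delta'}(u_s)\log|t|$ at the punctures, and $-b\log|t|$ at $a_0$.
Indeed, these coefficients add up to zero. The difference $V\circ\iota-G$ is bounded above near all the singular
points. So it extends to a subharmonic function on $\overline C$, which must be constant. But it tends to
$-\infty$ at $a_0$, a contradiction.
\end{proof}

\section{Formulation of main theorems}\label{formulation}

\subsection{Width Theorems}
In the first two theorems $\KK=\CC$, the curve $C\subset T$ is irreducible, and $Z$ is a non-empty finite subset of the compact torus.

\begin{theo}[Width Theorem for convex bodies]\label{th_general}
For every convex body $\Delta\subset M_\RR$,
$$\deg_\Delta C\geq\frac{\omega(\Delta,Z)}{19\sqrt n}\sum_{p\in Z}\mult_pC.$$
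\end{theo}

\begin{theo}[Width Theorem for symmetric bodies]\label{th_symmetric}
If $\Delta$ has a center of symmetry, then
$$\deg_\Delta C\geq\frac{\omega(\Delta,Z)}{3\log(24n)}\sum_{p\in Z}\mult_pC.$$
\end{theo}

Taking $Z=\{e\}$ we obtain \eqref{eq_main}. Every curve in characteristic zero is defined over a field
which embeds in $\CC$, so \eqref{eq_main} holds for every $\KK$ of characteristic zero.

\subsection{Lattice points on a hypersurface}

\begin{cor}\label{cor_flatness}
Suppose that a non-zero polynomial of degree at most $D$ on $M_\RR$ vanishes at all the interior lattice points of a convex body $\Delta$. Then
$$\omega(\Delta)\leq19\sqrt n\,(n+D).$$
If $\Delta$ has a center of symmetry, then $\omega(\Delta)\leq3(n+D)\log(24n)$.
\end{cor}

The point here is the coefficient of $D$, for which \eqref{eq_AI} gives $n$. For $D=0$ we recover the orders $n^{3/2}$ and
$n\log n$ of the flatness theorems in \cite{blps} and \cite{banaszczyk}; in this case \cite{wangxue} is stronger.

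\subsection{Positive characteristic}

\begin{theo}\label{th_charp}
Let $\mathrm{char}\,\KK=p>0$. For every $n$ there is an $n$-dimensional lattice simplex $\Delta$ such that
$$\eps_\KK(\Delta)\leq\frac{64\log(25pn^2)}{n}\,\omega(\Delta).$$
\end{theo}

Together with Theorem \ref{th_general}, this gives
$\eps_\CC(\Delta)/\eps_\KK(\Delta)\geq\sqrt n/(1216\log(25pn^2))$ for these simplices.

\section{Two analytic lemmata}\label{lemmata}

In this section $\KK=\CC$ and $0\in\Delta$. For $\eta>0$ we put
$$h_\eta(x)=\max(h_\Delta(x)-\eta,0).$$
This function is convex, and $0\leq h_\eta\leq h_\Delta$.

\begin{defi}\label{def_well}
Let $\eta,\nu,r,\delta>0$. A continuous psh function $U:N_\CC\to[-\infty,\infty)$ is a
\emph{well with parameters $(\eta,\nu,r,\delta)$} if
\begin{itemize}
\item $U$ is finite outside $0$, and $U(z)\leq\nu\log\|z\|+O(1)$ as $z\to0$;
\item $U(z)\leq h_\eta(x)$ for all $z=x+iy$;
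\item $U(z)>h_\eta(x)-\delta$ whenever $\|z\|\geq r$.
\end{itemize}
\end{defi}

We want wells whose error $\delta$ is much smaller than the order $\nu$ of the pole.

\begin{lemma}\label{lemma_wells}
Let $\eta,r>0$.
\begin{enumerate}
\item There is a well with $\nu=\eta/2$ and $\delta=\eta^2/r$.
\item Suppose that $\Delta=-\Delta$, $\rho>0$, and $r^2\geq\eta^2+\rho^2$. Then there is a well with
$$\nu=\frac{2\eta}{\pi},\qquad\delta=\frac{2\nu}{e^{\pi\rho/(2\eta)}-1}.$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemma_gluing}
Put $R=\frac\pi2\,\omega(\Delta,Z)$. If there is a well with parameters $(\eta,\nu,r,\delta)$ and $r<R$, then every irreducible curve $C$ satisfies
$$\nu\sum_{p\in Z}\mult_pC\leq\Big(1+\frac{8nR\,\delta}{(R-r)^2}\Big)\deg_\Delta C.$$
\end{lemma}

Note that the dimension enters only through the product $n\delta$.

\subsection{Using a half-plane or a strip}

\begin{proof}[Proof of Lemma \ref{lemma_wells}]
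In both cases we choose a domain $\Omega\subset\CC$ and a function $\varphi:\CC\to[-\infty,\infty)$, and we put
\begin{equation}\label{eq_U}
U(z)=\max_{\xi\in\Delta}\varphi(\la\xi,z\ra).
\end{equation}

(1) Let $\Omega=\{\re\zeta<\eta\}$. Define
$$\varphi(\zeta)=\nu\log\Big|\frac{\zeta}{2\eta-\zeta}\Big|\ \text{ on }\Omega,\qquad
\varphi(\zeta)=\re\zeta-\eta\ \text{ outside }\Omega.$$
The function $\varphi$ is negative on $\Omega$ and continuous, and it vanishes on $\partial\Omega$. It is harmonic outside
$\{0\}\cup\partial\Omega$. At the point $\eta+it$, its derivative in the direction $+1$ equals $1$ on the outer side, and it equals
$2\nu\eta/(\eta^2+t^2)\leq1$ on the inner side. So the Laplacian of $\varphi$ is a non-negative measure,
i.e., $\varphi$ is subharmonic. For $\zeta\in\Omega$ with $|\zeta|\geq r$ we have
$$\varphi(\zeta)\geq-\nu\log(1+2\eta/r)>-\eta^2/r=-\delta.$$

(2) Let $\Omega=\{|\re\zeta|<\eta\}$. Define
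$$\varphi(\zeta)=\nu\log\Big|\tan\frac{\pi\zeta}{4\eta}\Big|\ \text{ on }\Omega,\qquad
\varphi(\zeta)=|\re\zeta|-\eta\ \text{ outside }\Omega.$$
We use the identity
$$|\tan(a+ib)|^2=\frac{\sin^2a+\sinh^2b}{\cos^2a+\sinh^2b}.$$
It shows that $\varphi$ is negative on $\Omega$, continuous, and zero on $\partial\Omega$. At the points $\pm\eta+it$, the derivative in the outward direction equals
$1$ on the outer side, and it equals $\nu\frac{\pi}{2\eta}/\cosh\frac{\pi t}{2\eta}\leq1$ on the inner side.
Again $\varphi$ is subharmonic. If $\zeta\in\Omega$ and $|\zeta|\geq r$, then $|\im\zeta|>\rho$. The same identity gives
$|\tan(a+ib)|\geq\tanh|b|$, so
$$\varphi(\zeta)\geq\nu\log\tanh\frac{\pi\rho}{4\eta}
=-\nu\log\Big(1+\frac{2}{e^{\pi\rho/(2\eta)}-1}\Big)>-\delta.$$

The rest of the argument is common to both cases. Since $\Delta$ is compact, $U$ is continuous with values in $[-\infty,\infty)$.
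Each function under the maximum in \eqref{eq_U} is psh or identically $-\infty$, so $U$ is psh. The first condition
of Def.~\ref{def_well} holds because $\varphi$ is finite outside $0$ and $\varphi(\zeta)=\nu\log|\zeta|+O(1)$ near $0$.

If $h_\Delta(x)\geq\eta$, then some of the numbers $\la\xi,z\ra$ lie outside $\Omega$. The largest value of $\varphi$ at such
numbers is $h_\Delta(x)-\eta\geq0$; in case (2) we use $\Delta=-\Delta$ here. As $\varphi<0$ on $\Omega$, we get $U(z)=h_\eta(x)$ exactly.

If $h_\Delta(x)<\eta$, then all the numbers $\la\xi,z\ra$ lie in $\Omega$, so $U(z)<0=h_\eta(x)$. If, moreover, $\|z\|\geq r$, then one of these
numbers has modulus at least $r$, and therefore $U(z)>-\delta$.
\end{proof}

\subsection{Gluing a well into the torus}

\begin{proof}[Proof of Lemma \ref{lemma_gluing}]
First we check that the map $(p,z)\mapsto p\exp z$ is injective on $Z\times\{\|z\|<R\}$. Suppose that
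$p\exp z=p'\exp z'$ and $(p,z)\neq(p',z')$. Since $Z$ lies in the compact torus, $z-z'=2\pi iv$ for a non-zero $v\in N_\RR$, and
$\exp(2\pi iv)=p'p^{-1}$. This is impossible, because then
$$\omega(\Delta,Z)\leq\omega_v(\Delta)\leq2\|v\|=\frac{\|z-z'\|}{\pi}<\frac{2R}{\pi}=\omega(\Delta,Z).$$
So we have disjoint coordinate balls of radius $R$ around the points of $Z$, and $\Log(p\exp z)=x$ in each of them.

Take $\xi_j,c_j,Q$ from Lemma \ref{lemma_john}. Our cut-off function is
$$\psi(z)=\min_{\|z'\|\leq r}Q(z-z').$$
It vanishes for $\|z\|\leq r$, and $\psi(z)\geq(\|z\|-r)^2$ for $\|z\|\geq r$. The difference $Q-\psi$ is a maximum of
real affine functions of $z$, so it is convex. Also, $2Q(x)-Q(z)=\re\sum c_j\la\xi_j,z\ra^2$ is pluriharmonic. Adding these two functions, we see that
\begin{equation}\label{eq_psh}
2Q(x)-\psi(z)\ \text{ is psh on }N_\CC.
\end{equation}

Let $\beta(t)=t^2$ for $|t|\leq R$ and $\beta(t)=2R|t|-R^2$ for $|t|\geq R$. Then $\beta$ is convex and $\beta(t)\leq2R|t|$.
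The convex function $\widetilde Q(x)=\sum c_j\beta(\la\xi_j,x\ra)$ coincides with $Q(x)$ for $\|z\|<R$.

Fix $R'$ with $r<R'<R$ and put $\kappa=\delta/(R'-r)^2$. Consider
\begin{align*}
V_0&=h_\eta(x)+2\kappa\widetilde Q(x)&&\text{on }T,\text{ where }x=\Log,\\
V_1&=U(z)+\delta+\kappa\big(2Q(x)-\psi(z)\big)&&\text{on each coordinate ball.}
\end{align*}
The function $V_0$ is psh because it is convex in $x$, and $V_1$ is psh by \eqref{eq_psh}. On the balls,
$$V_1-V_0=\big(U(z)-h_\eta(x)\big)+\delta-\kappa\psi(z).$$
By Def.~\ref{def_well}, this difference is positive for $\|z\|=r$ and non-positive for $R'\leq\|z\|<R$.
Therefore the function
$$V=\begin{cases}
V_1&\text{on the balls, for }\|z\|\leq r,\\
\max(V_0,V_1)&\text{on the balls, for }r\leq\|z\|<R,\\
V_0&\text{outside the balls}
\end{cases}$$
is psh on $T$. It is finite outside $Z$ and has a pole of order at least $\nu$ at each point of $Z$.

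Outside a compact set we have $V=V_0$. Hence $V\leq h_{\Delta'}\circ\Log+\mathrm{const}$, where
$$\Delta'=\Delta+4\kappa R\sum_jc_j[-\xi_j,\xi_j].$$
The segment $[-\xi_j,\xi_j]$ is a translate of $2[0,\xi_j]$, and $[0,\xi_j]\subset\Delta$. So
$\deg_{[-\xi_j,\xi_j]}C\leq2\deg_\Delta C$. Since $\sum c_j=n$, we obtain
$\deg_{\Delta'}C\leq(1+8n\kappa R)\deg_\Delta C$. It remains to apply Lemma \ref{lemma_poles} and let $R'\to R$.
\end{proof}

\section{The proofs of the main theorems}\label{proofs}

\subsection{Proof of the Width Theorems}
Both statements are invariant under translations of $\Delta$. So we may assume that $0\in\Delta$, and that
$\Delta=-\Delta$ in the symmetric case. We write $\omega=\omega(\Delta,Z)$, $R=\pi\omega/2$, and $m=\sum_{p\in Z}\mult_pC$.

\begin{proof}[Proof of Theorem \ref{th_general}]
Use the first well of Lemma \ref{lemma_wells} with $r=R/3$ and $\eta=R/\sqrt{54n}$. Then $\delta=3\eta^2/R$, and
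$$\frac{8nR\,\delta}{(R-r)^2}=\frac{54n\eta^2}{R^2}=1.$$
Lemma \ref{lemma_gluing} gives
$$\deg_\Delta C\geq\frac{\nu m}{2}=\frac{\eta m}{4}=\frac{\pi\omega m}{8\sqrt{54n}}\geq\frac{\omega m}{19\sqrt n}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_symmetric}]
Put $\lambda=\log(24n)$ and note that $\lambda>\pi$. Use the second well of Lemma \ref{lemma_wells} with
$$\eta=\frac{\pi R}{4\lambda},\qquad\rho=\frac R2,\qquad r=\frac{3R}{5}.$$
This is allowed, because $\eta<R/4$ and $\frac1{16}+\frac14<\frac9{25}$. We have $\nu=R/(2\lambda)$ and
$\pi\rho/(2\eta)=\lambda$, so $\delta=R/(\lambda(24n-1))$. Thus
$$\frac{8nR\,\delta}{(R-r)^2}=\frac{50n}{\lambda(24n-1)}\leq\frac{50}{23\lambda}<1.$$
Lemma \ref{lemma_gluing} gives $\deg_\Delta C\geq\nu m/2=\pi\omega m/(8\lambda)\geq\omega m/(3\lambda)$.
\end{proof}

\subsection{Proof of Corollary \ref{cor_flatness}}
By \eqref{eq_main} it is enough to prove the following proposition. This is Demailly's criterion for
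the separation of jets \cite{demailly}, applied to flatness as in \cite[Section 5]{ambroito}.

\begin{prop}
If $\eps_\CC(\Delta)>n+D$, then no non-zero polynomial of degree at most $D$ vanishes at all the interior lattice points of $\Delta$.
\end{prop}

\begin{proof}
Choose a rational polytope $P\subset\Delta$ which contains a translate of $(1-t)\Delta$. For small $t>0$ we still have
$\eps_\CC(P)>n+D$. Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $P$. Let $v_j$ be the
primitive generators of its rays and $D_j$ the corresponding divisors. The $\QQ$-divisor $L=\sum a_jD_j$ with $a_j=h_P(-v_j)$ is nef and big.

Let $\sigma:\widetilde X\to X$ be the blow-up of $e$, with exceptional divisor $E$. By \eqref{eq_seshadri}, the divisor
$\sigma^*L-\eps_\CC(P)E$ is nef. Hence $\sigma^*L-(n+D)E$ is nef and big, and its fractional part has simple normal crossings.
We have $K_{\widetilde X}=\sigma^*K_X+(n-1)E$, so the Kawamata--Viehweg theorem \cite[Theorem 9.1.18]{positivity} gives
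$$H^1\big(\widetilde X,\sigma^*(K_X+\lceil L\rceil)-(D+1)E\big)=0.$$
Therefore the sections of $K_X+\lceil L\rceil$ realize all $D$-jets at $e$. These sections are spanned by the characters $\chi^\alpha$ with
$\la\alpha,v_j\ra\geq1-\lceil a_j\rceil$ for all $j$. This condition says that $\alpha$ is an interior point of $P$.

Let $\Phi$ be a polynomial of degree at most $D$ which vanishes at all such $\alpha$. The functional
$f\mapsto\Phi(\partial_z)(f\circ\exp)|_{z=0}$ depends only on the $D$-jet of $f$ at $e$, and it takes the value
$\Phi(\alpha)=0$ on $\chi^\alpha$. So it is zero on all $D$-jets, which means that $\Phi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{th_charp}}
The idea is to draw a line through many points of a well separated finite subgroup of the torus,
and then to pass to the quotient by this subgroup. We need Weil's estimate in the following form.

\begin{th_old}[Weil; see {\cite[Theorem 5.41]{lidl}}]
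Let $\theta$ be a multiplicative character of $\FF_q$ of order $d>1$, with $\theta(0)=0$. Let $f\in\FF_q[a]$ be a monic polynomial of positive degree
which has at most $m$ distinct roots and is not a $d$-th power. Then $|\sum_{a\in\FF_q}\theta(f(a))|\leq(m-1)\sqrt q$.
\end{th_old}

Put $\Lambda=\log(25pn^2)$. If $n<8\Lambda$, then the theorem follows from Example \ref{ex_subgroup}. So we assume that
$m=\lfloor n/(4\Lambda)\rfloor\geq2$; note that $m\geq n/(8\Lambda)$. Let $q$ be the smallest power of $p$ with $q\geq25m^2$.
Then $q\leq25pn^2$, and therefore
\begin{equation}\label{eq_count}
q^m\leq e^{n/4}.
\end{equation}
Choose distinct $t_1,\dots,t_m\in\FF_q$ and put $A=\FF_q\setminus\{t_1,\dots,t_m\}$. Fix a generator $\gamma$ of $\FF_q^*$, and let
$\theta(\gamma^l)=e^{2\pi il/(q-1)}$. For $k\in\{0,\dots,q-2\}^m$ put $f_k(a)=\prod_i(a-t_i)^{k_i}$.

\begin{lemma}\label{lemma_random}
There are $a_1,\dots,a_n\in A$, not necessarily distinct, with the following property: for each $k\neq0$ there is an index $j$ such that
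$\re\theta(f_k(a_j))\leq\cos\frac\pi4$.
\end{lemma}

\begin{proof}
Fix $k\neq0$. By Weil's estimate,
$$\Big|\sum_{a\in A}\theta(f_k(a))\Big|\leq(m-1)\sqrt q+m\leq m\sqrt q\leq\frac q5.$$
Since $|A|\geq24q/25$, the average of $\re\theta(f_k(a))$ over $A$ is less than $\frac14$. Let $b$ be the proportion of
$a\in A$ with $\re\theta(f_k(a))>\cos\frac\pi4$. Then $0.7\,b-(1-b)<\frac14$, so $b<\frac34$.

Now choose $a_1,\dots,a_n$ independently and uniformly in $A$. By \eqref{eq_count}, the probability that the property fails for some $k$ is less than
$e^{n/4}(3/4)^n<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_charp}]
Consider the line
$$\ell(t)=\Big(\frac{t-a_1}{t_1-a_1},\dots,\frac{t-a_n}{t_1-a_n}\Big)\in(\KK^*)^n,\qquad t\in\KK\setminus\{a_1,\dots,a_n\}.$$
Let $G\subset(\FF_q^*)^n$ be the group generated by $\ell(t_1),\dots,\ell(t_m)$. Each non-trivial element of $G$ has the form
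$(f_k(a_1),\dots,f_k(a_n))$ with $k\neq0$. Define the lattices
$$N=\Big\{v\in\tfrac1{q-1}\ZZ^n\ \Big|\ \big(\gamma^{(q-1)v_j}\big)_j\in G\Big\},\qquad
M=\Big\{\alpha\in\ZZ^n\ \Big|\ \prod_jg_j^{\alpha_j}=1\text{ for all }g\in G\Big\}.$$
They are dual to each other. Let $\Delta\subset M_\RR=\RR^n$ be the convex hull of $0$ and the standard basis vectors. Then
$(q-1)\Delta$ is a lattice simplex. The required inequality is homogeneous, so we may prove it for $\Delta$.

First we estimate the width. We have $\omega_v(\Delta)\geq\max_j|v_j|$. If $v\in\ZZ^n\setminus\{0\}$, this is at least $1$.
If $v\in N\setminus\ZZ^n$, then the corresponding element of $G$ is non-trivial. Lemma \ref{lemma_random} gives an index $j$ with
$\cos(2\pi v_j)\leq\cos\frac\pi4$, whence $|v_j|\geq\frac18$. So $\omega(\Delta)\geq\frac18$.

Next we produce the curve. The inclusion $M\subset\ZZ^n$ defines a finite homomorphism $(\KK^*)^n\to T$ which sends $G$ to $e$.
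Let $C$ be the image of the line, and let $d$ be the degree of the induced map $F:\PP^1\to\overline C$. The preimages of the punctures of $C$ are
exactly $\infty,a_1,\dots,a_n$. For the line, the vector of the puncture $\infty$ is $(1,\dots,1)$, and $h_\Delta$ equals $1$ on it.
The vectors of the other punctures have non-positive coordinates, so $h_\Delta$ vanishes on them. Each of these vectors is the vector
of the corresponding puncture of $C$ multiplied by the ramification index of $F$. Therefore $d\cdot\deg_\Delta C=1$.

On the other hand, $F$ maps $t_1,\dots,t_m$ into $\iota^{-1}(e)$. Hence $\mult_eC\geq|\iota^{-1}(e)|\geq m/d$. We conclude that
$$\eps_\KK(\Delta)\leq\frac1m\leq\frac{8\Lambda}{n}\leq\frac{64\Lambda}{n}\,\omega(\Delta).\qedhere$$
\end{proof}

\section{Discussion}\label{discussion}

We first restate the results as a condition on tropical curves. Then we summarize what is known about the best constant.

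\subsection{Examples and tropical multiple points}
Kalinin \cite{kalinin} looks for conditions which a tropical curve has to satisfy if it comes from a curve with an $m$-fold point.
Theorem \ref{th_symmetric} gives such a condition in any dimension.

\begin{ex}
Let $C$ be an irreducible complex curve with a point of multiplicity $m$. Suppose that it has $k$ punctures and that the vectors $u_s$ span $N_\RR$.
Let $B=\conv\{\pm u_s\}$ and take for $\Delta$ the polar body of $B$. Then $\deg_\Delta C\leq k$, and $\omega_v(\Delta)$ is twice the norm of $v$ with unit ball $B$.
After translating the singular point to $e$, Theorem \ref{th_symmetric} shows that the body
$$\frac{3k\log(24n)}{2m}\,B$$
contains a non-zero point of $N$. So a point whose multiplicity is much larger than $k\log n$ forces a lattice vector
which is much shorter than the vectors of the punctures.
\end{ex}

\begin{ex}
Let $C$ be the curve from the proof of Theorem \ref{th_charp}. A complex curve with the same vectors $u_s$ has the same $\Delta$-degree. By
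Theorem \ref{th_general}, its multiplicity at any point is at most $152\sqrt n\,\deg_\Delta C$. In characteristic $p$, the same tropical curve carries a point of
multiplicity at least $\frac{n}{8\Lambda}\deg_\Delta C$. Thus the multiplicity of a tropical point in the $\KK$-extrinsic
sense of \cite{kalinin} can depend very strongly on the characteristic.
\end{ex}

\subsection{The best constant}
Let $c_n(\KK)$ be the infimum of $\eps_\KK(\Delta)/\omega(\Delta)$ over all $n$-dimensional convex bodies. In positive characteristic,
a lower bound comes from Frobenius powers of the maximal ideal, as in \cite{mustata}. Let $\mu(\Delta)$ be the covering radius, i.e., the least $\mu$
such that $\mu\Delta+M=M_\RR$.

\begin{prop}\label{prop_frobenius}
If $\mathrm{char}\,\KK=p>0$, then $\eps_\KK(\Delta)\geq1/\mu(\Delta)$.
\end{prop}

\begin{proof}
Let $q$ be a power of $p$, and write $\mu=\mu(\Delta)$. The body $q\mu\Delta$ meets every class of $M$ modulo $qM$. The functions
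$\chi^{q\alpha}-1=(\chi^\alpha-1)^q$ vanish at $e$ to order at least $q$. So the Laurent polynomials supported in $q\mu\Delta$ realize all
$(q-1)$-jets at $e$. Given a curve $C\ni e$, choose such a polynomial of order $q-1$ at $e$ whose leading form does not vanish on the
tangent cone of $C$. Counting its zeros on $C^\circ$ gives $(q-1)\mult_eC\leq q\mu\deg_\Delta C$. Now let $q\to\infty$.
\end{proof}

Wang and Xue \cite[Theorem 1.1]{wangxue} prove that a convex body without interior lattice points has lattice width at most $2n$.
In other words, $\mu(\Delta)\omega(\Delta)\leq2n$. Combining this with our theorems, we obtain
$$\frac1{2n}\leq c_n(\KK)\leq\frac{64\log(25pn^2)}{n}\quad\text{if }\mathrm{char}\,\KK=p,
\qquad\qquad c_n(\CC)\geq\frac1{19\sqrt n}.$$
So in positive characteristic the order of $c_n$ is determined up to a factor $\log n$. Over $\CC$ it is not.

\medskip
\textbf{Question}: is $c_n(\CC)$ bounded below by a positive absolute constant? We know of no complex examples in which
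$\eps_\CC(\Delta)/\omega(\Delta)$ tends to zero. By Theorem \ref{th_charp}, a proof of such a bound would have to use the characteristic in an essential way.

\medskip
\textbf{Question}: does Theorem \ref{th_symmetric} remain true in positive characteristic? The bodies in Theorem \ref{th_charp} are simplices,
so that theorem says nothing about the symmetric case.

\end{document}
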